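\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\kk}{\mathbf k}\newcommand{\mm}{\mathfrak m}
\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\pa}{\partial}\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\DeclareMathOperator{\alt}{alt}\DeclareMathOperator{\Biv}{Biv}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pois}{Pois}\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Quantizations of cones and normal surfaces]{Classification of quantizations of canonical cones and of normal surfaces}
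\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the noncommutative deformations of a normal affine surface in characteristic zero are in natural bijection with its Poisson deformations. This extends Kontsevich's classification theorem to all normal surface singularities. In particular it classifies the quantizations of the canonical cones of curves, which Enriquez and Odesskii quantized by pseudodifferential operators. We compute the moduli for cones with a reduced divisor, and show that in genus $3,4,5$ the pseudodifferential quantization is not isomorphic to Kontsevich's.
\end{abstract}

\maketitle

\subsection*{Introduction}

Let $C$ be a smooth projective curve of genus $g$, let $K$ be its canonical bundle and $D$ an effective divisor. The ring $A^{(D)}=\bigoplus_{i\geq0}H^0(C,K(D)^{\otimes i})$ has a Poisson bracket of degree $1$. Enriquez and Odesskii proved that an algebra of formal pseudodifferential operators on $C$ quantizes it \cite[Theorem 2.1]{EO}. Our aim is to determine \emph{all} quantizations, for these cones and for every other normal affine Poisson surface. There are three results.

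(1) For any normal affine surface, associative deformations over a local Artin ring are in natural bijection with Poisson deformations (Theorem \ref{main}). The same holds for formal and for filtered quantizations of a given bracket. Nothing else is assumed about the singularities, and the bracket may degenerate arbitrarily.

(2) If $D\neq0$ is reduced, the quantizations of $A^{(D)}$ are parametrized by $H^1_{dR}(C-D)$. If $D=0$, one more parameter appears over the subspace $H^0(C,K)$ (Theorem \ref{moduli}).

(3) In genus $3,4,5$, the canonical cone can also be quantized using Kontsevich's product on the ambient space. The result was expected to be isomorphic to the pseudodifferential algebra \cite[Section 6.3]{EO}. It never is (Theorem \ref{compare}).

In Section \ref{final}, we show that normality cannot be dropped from (1).

For smooth varieties, the classification is due to Kontsevich \cite{K} and, in the algebraic setting, to Yekutieli \cite{Y}. Losev \cite{L} classified the filtered quantizations of conical symplectic singularities; in dimension two these are the Kleinian singularities. Quantizations of quasihomogeneous hypersurface singularities and of toric varieties were constructed in \cite{EG} and \cite{F}. Singular Poisson algebras need not be quantizable \cite{M}. Boutet de Monvel \cite{BM} classified the sheaves of star algebras on the cotangent bundle of a curve. The case $D=0$ of (2) is the counterpart of his result for the singular cone.

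The proof of (1) does not use the formality theorem. It rests on a canonical element of the group $HH^2(B,B\otimes B)$ of a deformation $B$. This group is Van den Bergh's dualizing bimodule \cite{VdB}, which Dolgushev \cite{D} described for quantizations of smooth varieties. The way we normalize the element is analogous to Karabegov's normalization of the trace density \cite{Kar}. To kill an obstruction we differentiate it, as in the $T^1$-lifting method of Ran and Kawamata \cite{Kaw}.

\section{Poisson deformations and quantizations of a normal surface}

\subsection{Deformations}

The field $\kk$ is algebraically closed of characteristic zero. Let $A$ be a finitely generated normal domain of dimension $2$, and $X=\Spec A$. An \emph{open set} means a nonempty principal open subset $V\subset X$; its ring is $A_V$. A \emph{bivector} is a skew-symmetric biderivation. The space $\Biv(A)$ of bivectors is the space of sections of $\wedge^2T$ over the smooth locus, and each of its elements is a Poisson bracket. For a bilinear map $\gamma$ we set $\alt\gamma(a,b)=\gamma(a,b)-\gamma(b,a)$.

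Let $S$ be a commutative $\kk$-algebra and $\mm$ a nilpotent ideal. A \emph{deformation} of $A$ over $(S,\mm)$ is a flat associative $S$-algebra $B$, together with an identification $B/\mm B=A\otimes S/\mm$. It can be written as $(A\otimes S,*)$. Isomorphisms are required to be the identity modulo $\mm$. Inner derivations of $B$ are nilpotent, so the lifts of the powers of an element of $A$ form an Ore set. Localization therefore gives a deformation $B_V$ of each $A_V$.

Let $R$ be a local Artin $\kk$-algebra with residue field $\kk$ and maximal ideal $\mm_R$. We write $\Ass_A(R)$ for the set of isomorphism classes of deformations over $(R,\mm_R)$. We write $\Pois_A(R)$ for the set of isomorphism classes of commutative deformations with an $R$-bilinear Poisson bracket vanishing modulo $\mm_R$.

\subsection{Formal and filtered versions}\label{versions}

Let $\pi\in\Biv(A)$. A \emph{formal quantization} of $(A,\pi)$ is a deformed product on $A[[\hbar]]$ whose commutator is $\hbar\pi$ modulo $\hbar^2$. A \emph{formal Poisson deformation} is a commutative deformed product, together with a Poisson bracket equal to $\pi$ modulo $\hbar$.

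Suppose that $A=\bigoplus_{i\geq0}A_i$, that $A_0=\kk$, and that $\pi$ has degree $1$. As in \cite{EO}, a \emph{filtered quantization} is an algebra $B=B^0\supset B^1\supset\cdots$ with a graded Poisson isomorphism $\gr B\to A$. We require $B$ to be complete and separated. A \emph{filtered Poisson deformation} is defined in the same way, with $B$ commutative and equipped with a Poisson bracket such that $\{B^i,B^j\}\subset B^{i+j+1}$. Isomorphisms must induce the identity of $A$.

After splitting the filtration, the product of $B$ is a sum $\sum_{n\geq0}m_n$ with $m_n$ of degree $n$. Passing to $\sum\hbar^nm_n$, and doing the same for brackets and isomorphisms, identifies filtered objects with formal ones that are homogeneous for $\deg\hbar=-1$.

\subsection{The cones}\label{cones}

Set $L=K(D)$ and assume $\deg L>0$. Then $A^{(D)}$ is normal of dimension $2$, and the complement of the vertex is $U=\Spec_C\bigoplus_{i\in\mathbb Z}L^{i}$. Let $z$ be a local coordinate at a point of multiplicity $m\geq0$ in $D$, and let $\eta=z^{-m}dz$, viewed as a function of degree $1$ on $U$. The bracket of \cite{EO} is
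$$\pi=z^m\eta^2\,\pa_z\wedge\pa_\eta .$$

\section{The classification theorem}

\subsection{Outline of the construction}

\begin{thm}\label{main}
Let $A$ be a finitely generated normal $\kk$-domain of dimension $2$.

1) There are bijections
$$q_R:\Pois_A(R)\to\Ass_A(R),$$
functorial in $R$ and compatible with isomorphisms of $A$. If $\mm_R^2=0$, then $q_R$ adds half the bracket to the product.

2) For every $\pi\in\Biv(A)$, there is a natural bijection between the isomorphism classes of formal Poisson deformations of $(A,\pi)$ and those of formal quantizations of $(A,\pi)$.

3) If $A$ and $\pi$ are graded as in Section \ref{versions}, the same holds for filtered Poisson deformations and filtered quantizations. This applies in particular to every $A^{(D)}$.
\end{thm}

The bracket of a Poisson deformation can be multiplied by a scalar $u$. We construct the corresponding operation on associative deformations.

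To every deformation $B$ we attach a class $\la(B)\in HH^2(B,B\otimes B)$. It is defined on the smooth locus by a universal formula, and it extends over the singular points because $X\times X$ has depth $4$. Multiplication takes $\la(B)$ to a class in $HH^2(B,B)$, that is, to a tangent vector to the space of deformations. We then consider polynomial families $B_u$ such that $u\,dB_u/du$ is this vector. We prove that such a family is freely determined by its value at $u=1$, and also by its Poisson limit at $u=0$.

We will use the Hochschild--Kostant--Rosenberg theorem (HKR). For a smooth algebra $O$ and a vector space $M$, it says that $HH^n(O,O\otimes M)=\wedge^n\mathrm{Der}(O)\otimes M$; for $n=2$ the isomorphism is $\alt$. The same description holds for the complex of formal polydifferential operators in two commuting derivations with coefficients in any commutative $\kk$-algebra, since this is the cobar complex of a polynomial coalgebra tensored with that algebra. The Hochschild differential is denoted by $\delta$.

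\subsection{Construction of the class $\la$}

\subsubsection{The groups $\La_V(M)$}

Let $B$ be a deformation over $(S,\mm)$ and $M$ an $S$-module. Consider the complexes of $S$-linear Hochschild cochains
$$\cC_V(M)=C_S(B,B_V\otimes_SM),\qquad \tC_V(M)=C_S(B,B_V\otimes_SM\otimes_SB_V),$$
the second being taken with the outer bimodule structure. They are exact functors of $M$. If an ideal $I$ kills $M$, they depend only on $B/IB$. Multiplication gives a surjection $\mu:\tC_V(M)\to\cC_V(M)$. We set
$$\La_V(M)=H^2\tC_V(M).$$

\begin{lemma}\label{depth}
1) The cohomology of both complexes is unchanged if $B$ is replaced by $B_V$. We have $H^i\tC_V(M)=0$ for $i<2$, so $\La_V$ is left exact.

2) If $V_1,\dots,V_r\subset V$ cover all but finitely many points of $V$, then the sequence
$$0\to\La_V(M)\to\prod_i\La_{V_i}(M)\to\prod_{i<j}\La_{V_i\cap V_j}(M)$$
is exact.

3) If $\mm M=0$, then $\alt\circ\mu:\La_V(M)\to\Biv(A_V)\otimes M$ is an isomorphism, and $\mu$ takes the class corresponding to a bivector $\pi$ to $[\pi/2]$.

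4) For $V'\subset V$, the restriction $\La_V(M)\to\La_{V'}(M)$ is injective.
\end{lemma}

\begin{proof}
For 1), and for the claim below, filtering $M$ by the $\mm^nM$ reduces us to the case $\mm M=0$. The complexes then compute Ext groups over $A\otimes A$. The module $A$ has a resolution by finitely generated free modules, so $M$ factors out and Ext commutes with localization. The ring $A\otimes A$ is Cohen--Macaulay of dimension $4$, and the diagonal $\Delta$ has codimension $2$. This gives 1).

We claim that the total complex of $\tC_V\to\prod\tC_{V_i}\to\prod\tC_{V_i\cap V_j}\to\cdots$ is acyclic in degrees $\leq3$. For $\mm M=0$ it computes
$$R\Hom_{V\times V}(\cO_\Delta,R\Gamma_W\cO_{V\times V})\otimes M,$$
where $W$ is the complement of $\bigcup V_i\times V_i$. We may replace $W$ by the finite set $W\cap\Delta$. The local cohomology is then concentrated in degree $4$, which proves the claim. Together with 1), the spectral sequence of the double complex gives 2).

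If $V$ is smooth, the isomorphism in 3) follows from the Koszul resolution of $\Delta$ and HKR. The general case follows from 2). Exchanging the two arguments of a cochain, and also the two factors of $A_V\otimes A_V$, gives an involution of $\La_V(M)$. It changes the sign of $\alt\circ\mu$, so it equals $-1$. Hence $\mu$ lands in the skew-symmetric part of the cohomology, which proves the rest of 3). Finally, 4) follows from 3) and left exactness, by filtering $M$.
\end{proof}

We use 3) as an identification. We also define a projector $p$ of $HH^2(A_V)$ by $p[\gamma]=[\frac12\alt\gamma]=\mu(\alt\gamma)$. Its kernel is that of $\alt$.

\subsubsection{Description by differential operators}

Suppose that $O=A_V$ has \'etale coordinates. Set $\Omega=\Omega^2_O$, and let $\cD$ be the space of differential operators $\Omega\to O$. A differential operator $G$ on $O$ has an adjoint $G^t$ on $\Omega$. For a product $*$, we write $l_a$ and $r_a$ for left and right multiplication by $a$.

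\begin{lemma}\label{kernels}
If $B_V=(O\otimes S,*)$ and $*$ is bidifferential, then
$$\La_V(M)=\{\Phi\in\cD\otimes M\mid l_a\Phi=\Phi r_a^t\text{ for all }a\},$$
naturally in $V$, $S$ and $M$. An isomorphism of products given by a differential operator $G$ acts by $\Phi\mapsto G\Phi G^t$. For the undeformed product, the right side is $\Hom_O(\Omega,O)\otimes M=\Biv(O)\otimes M$, and the identification is $\alt\circ\mu$.
\end{lemma}

\begin{proof}
Take the \v Cech complex $O\otimes O\to\prod(O\otimes O)_{h_i}\to\cdots$ for generators $h_i$ of the ideal of $\Delta$. Differential operators act on it in each factor. Its only cohomology is $H^2_\Delta(O\otimes O)$. By Sato's description of differential operators by kernels \cite{SKK}, this is $\cD$, with $G_1\otimes G_2$ acting by $\Phi\mapsto G_1\Phi G_2^t$.

Tensored with $M$, the complex becomes a complex of $B_V$-bimodules. Its localized terms have zero Hochschild cohomology. Indeed, we may assume $\mm M=0$, and then $h_i$ acts on this cohomology both invertibly and by zero. Hence $\La_V(M)=HH^0(B_V,\cD\otimes M)$, which is the stated formula.

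For the undeformed product and coordinates $x,y$, the kernel $1/(x_1-x_2)(y_1-y_2)$ is the class of the Koszul complex. It corresponds to $\pm\pa_x\wedge\pa_y$ on both sides. We fix the universal sign in Sato's isomorphism so that the two agree.
\end{proof}

\subsubsection{A universal formula}

Let $P=\kk[\pa_x^i\pa_y^jf\mid i,j\geq0]$ be the ring of differential polynomials in an indeterminate $f$, graded by the degree in $f$. Operators with coefficients in $P$ are formal expressions, so identities between them can be specialized. By HKR, there are no obstructions to constructing a unital associative product
$$a*_fb=ab+\tfrac12f(a_xb_y-a_yb_x)+\sum_{n\geq2}m_n(a,b),$$
where $m_n$ is bidifferential with coefficients of degree $n$. We fix such a product once and for all.

\begin{lemma}\label{universal}
There is a unique series $\Phi_f=\sum_{n\geq1}\Phi_n$ of differential operators from $2$-forms to functions, with $\Phi_n$ having coefficients in $P$ of degree $n$, such that $\Phi_1=f\,\pa_x\wedge\pa_y$ and
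\begin{equation}\label{central}
l_a\Phi_f=\Phi_fr_a^t,\qquad r_a\Phi_f=\Phi_fl_a^t .
\end{equation}
Uniqueness persists if $P$ is replaced by a larger graded differential domain whose fraction field has field of constants $\kk$.
\end{lemma}

\begin{proof}
Set $e=dx\wedge dy$. The differential operator $a\mapsto r_a^te$ is invertible. So the first equation is equivalent to $\Phi(r_a^te)=a*w$, where $w=\Phi(e)$ is arbitrary. Define $\sigma$ by $l_b^te=r_{\sigma(b)}^te$. Since left and right multiplications commute, $\sigma$ is an automorphism of $*_f$. Integration by parts gives $\sigma(b)=b+f_xb_y-f_yb_x+\cdots$. The second equation becomes
\begin{equation}\label{normal}
w*b=\sigma(b)*w,\qquad w=f+w_2+w_3+\cdots .
\end{equation}
In degree $n+1$, it expresses $f\,dw_n-w_n\,df$ as a differential polynomial in $f,w_2,\dots,w_{n-1}$.

If two solutions first differ in degree $n\geq2$, by $w'$, then $d(w'/f)=0$. So $w'/f$ is a constant of positive degree, and $w'=0$. This proves uniqueness.

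{\it (a) Closed forms.} We show that a closed form $a\,dx+b\,dy$, with $a,b\in P[f^{-1}]$ of degree $n\neq0$, is exact. Let $\mathsf a,\mathsf b$ be the linearizations of $a,b$ with respect to $f$. They are differential operators, and $\pa_y\mathsf a=\pa_x\mathsf b$. The ring of operators is a free left $\kk[\pa_x,\pa_y]$-module, so $\mathsf a=\pa_x\mathsf h$ and $\mathsf b=\pa_y\mathsf h$ for some $\mathsf h$. By Euler's identity, $\mathsf a(f)=na$ and $\mathsf b(f)=nb$. So $\mathsf h(f)/n$ is a primitive.

{\it (b) A solution over $P[f^{-1}]$.} Consider the automorphism $\tau:b\mapsto w^{-1}*\sigma(b)*w$. For $w=f$, it has no term of degree $1$. Suppose that $w$ has been chosen so that $\tau=1+v+\cdots$, with $v$ of degree $n+1\geq2$. Since $\tau$ preserves products and commutators, $v$ is a vector field preserving $f\pa_x\wedge\pa_y$. So $i_v(e/f)$ is closed of degree $n$. By (a), $v$ is the Hamiltonian vector field of an element $h$ of degree $n$. Adding $\pm fh$ to $w$ removes $v$. Induction gives a solution of \eqref{normal}.

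{\it (c) There are no poles.} Suppose that $w_2,\dots,w_{n-1}\in P$, and that $w_n=h/f^m$ with $m\geq1$ and $h\in P$ not divisible by $f$. Then
$$f\pa_xw_n-w_nf_x=h_xf^{1-m}-(m+1)hf_xf^{-m}$$
is not in $P$. This contradicts \eqref{normal}.
\end{proof}

\subsubsection{Independence of the chart}

Let $O=A_V$ be as in Lemma \ref{kernels}. \emph{Coordinates} on $O\otimes S$ are two elements $x,y$ congruent modulo $\mm$ to \'etale coordinates of $O$. They define $S$-derivations $\pa_x,\pa_y$. A \emph{chart} of $B_V$ consists of such coordinates, an element $f\in O\otimes\mm$, and an isomorphism $\phi:B_V\to(O\otimes S,*_f)$. By Lemma \ref{kernels}, a chart gives an element $\phi^{-1}(\Phi_f)\in\La_V(\mm)$.

\begin{lemma}\label{charts}
1) Given coordinates $x,y$ and elements $\hat x,\hat y\in B_V$ with the same reductions, there is a unique chart with these coordinates such that $\phi(\hat x)=x$ and $\phi(\hat y)=y$.

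2) The element $\phi^{-1}(\Phi_f)$ does not depend on the chart.
\end{lemma}

\begin{proof}
1) Let $J$ be the last nonzero power of $\mm$. By induction we have $(f,\phi)$ modulo $J$. Lift $f$, and lift $\phi$ to a linear map. The failure of $\phi$ to be multiplicative is a $2$-cocycle of $O$ with values in $O\otimes J$. By HKR, exactly one lift of $f$ makes it a coboundary. Then $\phi$ can be made multiplicative, uniquely up to a derivation $O\to O\otimes J$. This derivation is fixed by the conditions on $\hat x$ and $\hat y$.

2) We first work universally. Let $P'$ be the ring of differential polynomials in $f,x',y'$, with the Jacobian $j=x'_xy'_y-x'_yy'_x$ inverted, graded by the degree in $f$. It has derivations $\pa_{x'},\pa_{y'}$; primes will denote the formulas built from them. The induction of 1), carried out with formal operators, gives series $f'=jf+\cdots$ and $G=1+\cdots$ such that $G$ is an isomorphism from $*_f$ to $*'_{f'}$ fixing $x'$ and $y'$. The operator $G^{-1}\Phi'_{f'}(G^t)^{-1}$ satisfies \eqref{central}, and its leading term is $jf\,\pa_{x'}\wedge\pa_{y'}=\Phi_1$. By uniqueness in Lemma \ref{universal},
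\begin{equation}\label{transition}
G\Phi_fG^t=\Phi'_{f'} .
\end{equation}

Now take two charts $(x,y,f,\phi)$ and $(x',y',f',\phi')$. Let $\alpha$ be an automorphism of the commutative $S$-algebra $O\otimes S$ which is trivial modulo $\mm$. It is the exponential of a derivation, so it is a differential operator, and $\alpha^t$ is the inverse of its action on $2$-forms. Transporting a chart by $\alpha$ therefore does not change the associated element of $\La_V(\mm)$. By \'etaleness, we can transport the second chart so that $\phi'\phi^{-1}$ fixes $x'$ and $y'$. By 1), $\phi'\phi^{-1}$ and $f'$ are then the specializations of the universal $G$ and $f'$. So \eqref{transition} applies.
\end{proof}

The smooth locus of $X$ is covered by open sets with \'etale coordinates, and its complement is finite. By Lemmas \ref{depth} and \ref{charts}, the local elements glue to a class
$$\la(B)\in\La_X(\mm).$$
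It is compatible with isomorphisms, base change and localization.

\begin{prop}\label{lambda}
1) $\la(B)=0$ if and only if $B$ is commutative.

2) Let $I\subset\mm$ be an ideal with $I^2=0$ and $B/IB$ commutative. Then $\la(B)\in\La_X(I)$, and $\alt\mu\la(B)$ is the commutator of $B$.

3) Let $J\subset\mm$ be an ideal with $J\mm=0$, and let $B,B'$ lift the same deformation $\bar B$ over $S/J$. Their commutators are maps $\bar B\times\bar B\to\bar B\otimes_{S/J}\mm$, which differ by a bivector $\beta\in\Biv(A)\otimes J$. We have $\la(B')-\la(B)=\beta$ in $\La_X(\mm)$.
\end{prop}

\begin{proof}
By Lemma \ref{depth}, 4), we may work in a chart. Both $\Phi_f(dx\wedge dy)$ and $[x,y]$ equal $f$ plus terms of degree $\geq2$ in $f$. Since $f\in O\otimes\mm$, each of them vanishes if and only if $f=0$. This gives 1).

In 2), it follows that $f\in O\otimes I$. Then $\Phi_f$ and the commutator both equal $f\pa_x\wedge\pa_y$. In 3), choose charts that agree modulo $J$. Then $\Phi_{f'}-\Phi_f$ and $\beta$ both equal $(f'-f)\pa_x\wedge\pa_y$.
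\end{proof}

\subsection{Euler families}

From now on, $S=R[u]$ and $\mm=\mm_R[u]$. An $S$-multilinear map on $A\otimes S$ is determined by its restriction to $A$, and a dot denotes its derivative with respect to $u$.

An \emph{Euler family} over $R$ is a deformation $(A\otimes S,*)$ together with a $2$-cocycle $\ell\in\tC_X(\mm)$ such that
\begin{equation}\label{euler}
\mu\ell=\dot*,\qquad u[\ell]=\la(*).
\end{equation}
Its \emph{value at $1$} is the product $*(1)$ on $A\otimes R$. By Proposition \ref{lambda}, 1), the product $*(0)$ is commutative. The \emph{value at $0$} is this product together with the Poisson bracket $\alt\dot*(0)$.

An \emph{isomorphism} $(*,\ell)\to(*',\ell')$ is a pair $(G,\varepsilon)$, where $G$ is an isomorphism of deformations and $\varepsilon\in\tC_X(\mm)$ is a $1$-cochain, such that
\begin{equation}\label{iso}
\ell=G^*\ell'+\delta\varepsilon,\qquad\mu\varepsilon=G^{-1}\dot G .
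\end{equation}
It induces isomorphisms of the values at $0$ and at $1$. Composition is given by $(G_2,\varepsilon_2)(G_1,\varepsilon_1)=(G_2G_1,\varepsilon_1+G_1^*\varepsilon_2)$.

Euler families can be pulled back. Let $G$ be any $S$-linear map that is the identity modulo $\mm$. The product $*=G^*(*')$ satisfies $\dot*=G^*(\dot*')+\delta(G^{-1}\dot G)$. So for any $\varepsilon$ with $\mu\varepsilon=G^{-1}\dot G$, formula \eqref{iso} defines an Euler family.

\begin{prop}\label{lifting}
Let $c\in\{0,1\}$, and let $J\subset\mm_R$ be an ideal with $J\mm_R=0$.

1) Let $\bar\cE=(\bar*,\bar\ell)$ be an Euler family over $R/J$. Every lift to $R$ of its value at $c$ is the value at $c$ of an Euler family lifting $\bar\cE$.

2) Let $\cE,\cE'$ be Euler families over $R$. Suppose that we are given an isomorphism of their reductions modulo $J$ and an isomorphism of their values at $c$, which agree modulo $J$. Then both are induced by an isomorphism $\cE\to\cE'$.
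\end{prop}

\begin{proof}
Fix $\bar\cE$ and a lift of its value at $c$, and let $\bar B$ be the algebra underlying $\bar\cE$. Since $J\mm=0$, the complexes $\cC_V$ and $\tC_V$ with coefficients in $\mm$, $J[u]$ or $\mm/J[u]$ are determined by $\bar B$. Moreover,
$$H^n\cC_V(J[u])=HH^n(A_V)\otimes J[u].$$

A \emph{product over $V$} is an associative $S$-bilinear product on
$$A\otimes S+A_V\otimes J[u]\subset A_V\otimes S$$
making it a square-zero extension of $\bar B$ by the bimodule $A_V\otimes J[u]$. The products over $V$, if there are any, form a torsor under the $2$-cocycles of $\cC_V(J[u])$. Each of them gives a product over every $V'\subset V$. It also gives, by Ore localization, a deformation of $A_V$ lifting $\bar B_V$, and hence a class $\la(*)\in\La_V(\mm)$. By Proposition \ref{lambda}, 3),
\begin{equation}\label{variation}
\la(*+\gamma)=\la(*)+\alt\gamma .
\end{equation}
A \emph{lift over $V$} is a product over $V$ with a cocycle $\ell\in\tC_V(\mm)$ reducing to $\bar\ell$, such that \eqref{euler} holds and the value at $c$ is the prescribed one. We have to find a lift over $X$.

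{\it (a) Two lifts over $V$ differ by coboundaries.} They differ by $2$-cocycles $\gamma\in\cC_V(J[u])$ and $\zeta\in\tC_V(J[u])$. By \eqref{euler}, \eqref{variation} and the left exactness of $\La_V$, we have
$$\dot\gamma=\mu\zeta,\qquad u[\zeta]=\alt\gamma\quad\text{in }\La_V(J[u]).$$
Hence $u[\dot\gamma]=p[\gamma]$. Since $p$ is a projector, this means that
\begin{equation}\label{linear}
[\gamma]=\gamma_0+u\gamma_1,\qquad p\gamma_0=0,\qquad p\gamma_1=\gamma_1 .
\end{equation}
If $c=1$, then $\gamma_0+\gamma_1=0$. If $c=0$, then $\gamma_0=0$ and $\alt\gamma_1=0$. In both cases $[\gamma]=0$, and then $[\zeta]=0$.

{\it (b) If there is a product over $V$, there is a lift over $V$.} Adding a cocycle independent of $u$, we arrange that $*(c)$ is the prescribed product. The image $\pi_0$ of $\la(*)$ at $u=0$ vanishes modulo $J$, so it is a bivector with coefficients in $J$. If $c=0$, it is zero, because $*(0)$ is commutative. If $c=1$, we make it zero by adding $\frac12(u-1)\pi_0$ to $*$.

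By left exactness, $\la(*)$ is now uniquely divisible by $u$ in $\La_V(\mm)$, and the quotient reduces to $[\bar\ell]$. Represent the quotient by a cocycle $\ell$ lifting $\bar\ell$. Then $\dot*-\mu\ell$ is a cocycle of $\cC_V(J[u])$; write its class as $\sum\theta_nu^n$. Proposition \ref{lambda}, 2), applied modulo $u^2$ with $I=u\mm_R$, shows that $p\theta_0=0$.

Let $\gamma$ be a cocycle with class $\sum\gamma_nu^n$, where $p\gamma_0=0$. Add $\gamma$ to $*$, and add to $\ell$ a cocycle of class $u^{-1}\alt\gamma$. This preserves the second equation of \eqref{euler}, and replaces $\theta_{n-1}$ by $\theta_{n-1}+(n-p)\gamma_n$. The operator $n-p$ is invertible for $n\geq2$, and $p\theta_0=0$. So we can kill all the $\theta_n$ with a polynomial $\gamma$, and the components $\gamma_0\in\ker p$ and $p\gamma_1$ remain free.

If $c=1$, choose these components so that $\sum\gamma_n=0$. If $c=0$, take $\gamma_0=0$ and choose $p\gamma_1$ so that the bracket becomes the prescribed one. This is possible because two lifts of the bracket differ by a bivector with coefficients in $J$. In both cases we can take the representative $\gamma$ with $\gamma(c)=0$. Now $\dot*-\mu\ell$ is a coboundary in $\cC_V(J[u])$. Since $\mu$ is surjective, we remove it by adding a coboundary to $\ell$.

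{\it (c) There is a product over $X$.} Choose an $S$-bilinear lift $*$ of $\bar*$ to $A\otimes S$, not necessarily associative, such that $*(c)$ is the prescribed product. Its associator $o$ is a $3$-cocycle of $\cC_X(J[u])$, and $o(c)=0$. A product over $V$ exists if and only if $[o]$ vanishes in $HH^3(A_V)\otimes J[u]$. By HKR, this holds for smooth $V$.

Cover the smooth locus by open sets $V_i$. By (b), there are lifts $(*_i,\ell_i)$ over them. By (a), the classes $[\ell_i]$ agree on the intersections. By Lemma \ref{depth}, they glue to a class in $\La_X(\mm)$, which reduces to $[\bar\ell]$. So $\bar\ell$ lifts to a cocycle $\ell\in\tC_X(\mm)$. Differentiating the associator, we get
$$\dot o=-\delta(\dot*)=-\delta(\dot*-\mu\ell),$$
and $\dot*-\mu\ell$ lies in $\cC_X(J[u])$. Thus the polynomial $[o]\in HH^3(A)\otimes J[u]$ has zero derivative. It vanishes at $c$, so it is zero. Together with (b), this proves 1).

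{\it (d) Proof of 2).} Lift the given isomorphism $(\bar G,\bar\varepsilon)$ to a linear map $G$ with the prescribed value at $c$ and a cochain $\varepsilon$ with $\mu\varepsilon=G^{-1}\dot G$. After pulling back $\cE'$ by $(G,\varepsilon)$, we may assume that $\cE$ and $\cE'$ are two lifts over $X$ of the same data.

By (a), $\cE-\cE'=(\gamma,\delta\varepsilon_1)$ with $\varepsilon_1\in\tC_X(J[u])$. Set $\beta=\int_c^u\mu\varepsilon_1\,du$. Since $\dot\gamma=\delta\mu\varepsilon_1$ and $\gamma(c)=0$, we have $\gamma=\delta\beta$. So $(1+\beta,\varepsilon_1)$ is an isomorphism $\cE\to\cE'$, which is trivial modulo $J$ and at $c$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{lifting} by induction on the length of $R$. Every Poisson deformation is the value at $0$ of an Euler family, and every associative deformation is the value at $1$ of an Euler family. If two families have isomorphic values at one of these points, they are isomorphic, and so are their values at the other point. We define $q_R$ to take the value at $0$ to the value at $1$. It is therefore well defined and bijective. It is natural because $\la$ is.

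If $\mm_R^2=0$, take $J=\mm_R$ and compare a family with the trivial one. The computation leading to \eqref{linear} shows that the two values differ by half the bracket. This proves 1).

For 2), multiply the bracket of a formal Poisson deformation by $\hbar$, and apply Proposition \ref{lifting} along the tower $\kk[\hbar]/(\hbar^n)$. It gives compatible families and compatible isomorphisms, so the same argument applies in the limit. By the case $n=2$, the leading bracket $\pi$ is preserved.

For 3), grade $R=\kk[\hbar]/(\hbar^n)$ by $\deg\hbar=-1$, and set $\deg u=0$. Use only open sets defined by homogeneous elements. They cover the smooth locus, which is either $X$ or the complement of the vertex; in the first case we cover only this complement, which is enough for Lemma \ref{depth}.

For a graded deformation and a graded module $M$, the cohomology of $\cC_V(M)$ and of $\tC_V(M)$ is the direct sum of its homogeneous parts, each computed by homogeneous cochains. This reduces to the case $\mm M=0$, where $A$ has a graded resolution by finitely generated free $A\otimes A$-modules. By naturality, $\la$ is invariant under the action of $\kk^\times$, so it has degree $0$. Hence all choices in the proof of Proposition \ref{lifting} can be made in degree $0$. This gives the homogeneous version of 2), which is 3) by Section \ref{versions}. \qed

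\section{An explicit case: cones with a reduced divisor}

Let $\mathcal Q$ be the set of isomorphism classes of filtered quantizations of $A^{(D)}$.

\begin{thm}\label{moduli}
Assume that $D$ is reduced and $\deg K(D)>0$. There is a natural surjection $\mathcal Q\to H^1_{dR}(C-D)$.

1) If $D\neq0$, it is bijective. So $\mathcal Q$ is an affine space of dimension $2g+\deg D-1$.

2) If $D=0$, the fiber over $a$ is a point when $a\notin H^0(C,K)$, and a torsor under $H^1(C,K)\simeq\kk$ when $a\in H^0(C,K)$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, we have to classify homogeneous formal Poisson deformations.

{\it (a) Reduction to $U$.} Such a deformation of $A^{(D)}$ localizes to $U$, and by normality it is recovered by taking global sections. Conversely, take a homogeneous deformation of $U$. The obstructions to lifting a function of degree $i\geq1$ lie in the groups $H^1(C,L^{i+n})$ with $n\geq1$, which vanish. Constants also lift. So the global sections form a deformation of $A^{(D)}$.

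Commutative deformations of $U$ are locally trivial. The step of order $\hbar^n$ is therefore governed by the complex
$$\cK_n=\big[(T_U)_n\xrightarrow{[\pi,\cdot]}(\wedge^2T_U)_{n+1}\big]$$
of sheaves on $C$, placed in degrees $0$ and $1$ (compare \cite{N}). Obstructions lie in $\HH^2(\cK_n)$, extensions form a torsor under $\HH^1(\cK_n)$, and automorphisms of an extension are given by $\HH^0(\cK_n)$.

{\it (b) Computation of $\HH^*(\cK_n)$.} The vector fields and bivectors tangent to the preimage of $D$ form a subcomplex. Since $D$ is reduced, the local formula for $\pi$ in Section \ref{cones} shows that the quotient is acyclic. It also shows that $\pi$ identifies the subcomplex with the part of degree $n-1$ of $[\Omega^1_U(\log D)\to\Omega_U^2(\log D)]$.

Let $E$ be the Euler vector field. For $n\geq2$, Cartan's formula shows that the full logarithmic de Rham complex is acyclic in degree $n-1$. So $\cK_n\simeq L^{n-1}$. Hence $\HH^2(\cK_n)=0$, and $\HH^1(\cK_n)=0$ except when $n=2$ and $D=0$.

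For $n=1$, contraction with $E$ maps the complex onto the logarithmic de Rham complex of $C$, with kernel $L$ in degree $0$. We get an exact sequence
$$0\to H^0(L)\to\HH^0(\cK_1)\to\kk\to H^1(L)\to\HH^1(\cK_1)\to H^1_{dR}(C-D)\to0 .$$
If $D\neq0$, then $H^1(L)=0$. If $D=0$, the map $\kk\to H^1(K)$ is given by $\pm c_1(K)\neq0$. In both cases $\HH^1(\cK_1)=H^1_{dR}(C-D)$. This gives the surjection and proves 1).

{\it (c) The case $D=0$.} The fiber over $a$ is the quotient of a torsor under $\HH^1(\cK_2)=H^1(K)$ by the automorphisms of the first-order deformation. These form the group $\HH^0(\cK_1)=H^0(K)$, where $\beta\in H^0(K)$ corresponds, up to sign, to the Poisson vector field $v=\beta E$. Conjugating the gluing data by $e^{\hbar v}$ shows that $v$ acts by the translation $\pm\mathcal L_va$.

Represent $a$ by $1$-forms $\alpha_{ij}$ and $2$-forms $\sigma_i$ with $d\alpha_{ij}=\sigma_j-\sigma_i$. By Cartan's formula, $\mathcal L_va$ is cohomologous to $(d\,i_v\alpha_{ij},0)$. So it corresponds to $\beta\cdot[i_E\alpha_{ij}]\in H^1(K)$. Here $[i_E\alpha_{ij}]$ is the image of $a$ in $H^1(\cO_C)=H^1_{dR}(C)/H^0(K)$. By Serre duality, these translations fill $H^1(K)$ if this image is nonzero, and they vanish otherwise.
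\end{proof}

\section{Comparison with Kontsevich quantization}

Let $\kk=\CC$ and $D=0$, and assume that the canonical model of $C$ is a complete intersection. So $g=3,4$ or $5$, and
$$A=\CC[x_1,\dots,x_g]/(Q_1,\dots,Q_{g-2}),\qquad\deg Q_a=e_a+1,$$
where $(e_a)=(3)$, $(1,2)$ or $(1,1,1)$. Thus $\sum e_a=3$. We set $N=\sum e_a^2$.

After scaling $Q_1$, the bracket of $A$ is induced by the cubic bracket
$$\pi(F_1,F_2)=dF_1\wedge dF_2\wedge dQ_1\wedge\dots\wedge dQ_{g-2}\,/\,dx_1\wedge\dots\wedge dx_g$$
(see \cite[Section 1.2]{EO}). Equip $\CC[[x_1,\dots,x_g]]$ with Kontsevich's product, normalized so that the commutator begins with $\pi$.

We use two facts from \cite[Section 8]{K}. First, there is a map $F\mapsto\widehat F=F+\cdots$, given by a sum over graphs without loops, which takes Casimir functions to central elements. Second, for a linear bracket this map is the Duflo map: the operator $1+\frac1{48}\tr(\ad^2)+\cdots$, followed by symmetrization.

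Let $B^K$ be the quotient of Kontsevich's algebra by the $\widehat Q_a$. It is a filtered quantization of $A$. Its center is $\CC$, so other central lifts of the $Q_a$ give the same quotient. Let $B^\Psi$ be the algebra of regular formal pseudodifferential operators on $C$, which is the quantization of \cite{EO}.

\begin{thm}\label{compare}
The $\CC$-algebras $B^K$ and $B^\Psi$ are not isomorphic.
\end{thm}

\begin{proof}
For a polynomial $F$ and elements $\hat x_i$ of an algebra, let $F(\hat x)$ denote the symmetrized evaluation. In a local coordinate $z$, write $x_i=v_i(z)\,dz$ and $v=(v_1,\dots,v_g)$. Write $dQ_a$ for the differential of $Q_a$ at $v$, and set $H_a=dQ_a(v'')$. We compute the symbols of the $Q_a(\hat x)$ in both algebras.

{\it (a) In $B^\Psi$.} Take $\hat x_i=\pa^{-1}v_i$; these operators do not depend on $z$. Represent $\sum_{n\geq1}a_n(z)\pa^{-n}$ by the formal kernel $\sum a_n(z)(z-w)^{n-1}/(n-1)!$. The product of operators becomes the convolution $\int_w^zk_1(z,t)k_2(t,w)\,dt$. For $F$ homogeneous of degree $d$, the kernel of $F(\hat x)$ is
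$$-\frac1{d!}\,\pa_wF\Big(\int_w^zv\Big),$$
as one checks on powers of linear forms. With $h=z-w$, we have $\int_w^zv=hv+\frac{h^3}{24}v''+\cdots$, evaluated at the midpoint. Since $Q_a(v)=0$, the element $Q_a(\hat x)$ has filtration degree at least $e_a+3$, and its symbol in that degree is
\begin{equation}\label{psi}
\tfrac1{24}(e_a+2)(e_a+3)H_a .
\end{equation}

{\it (b) In $B^K$.} Take $\hat x_i=x_i$. For homogeneous $F$, both $\widehat F$ and $F(\hat x)$ are sums of contractions of derivatives of $F$ and of copies of $\pi$, in which no copy of $\pi$ differentiates itself. By skew-symmetry there is no such contraction with one copy of $\pi$. With two copies there is only $\kappa^{ij}\pa_i\pa_jF$, where $\kappa^{ij}=\pa_k\pi^{il}\pa_l\pi^{jk}$. Its coefficient is universal, so it can be read off from the linear case:
$$\widehat F=F(\hat x)+\tfrac1{48}\kappa^{ij}\pa_i\pa_jF+\cdots .$$

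Choose vectors $\nu_a$ with $dQ_a(\nu_b)=\delta_{ab}$. Let $s,t,n_a$ be the linear coordinates dual to the basis $v,v',\nu_a$ at the chosen point. There, $\{s,t\}=\pm1$; the sign does not affect $\kappa$, and we take it to be $+$. At the point $v$, Euler's identity gives $\pa_s\pa_kQ_a=e_a\delta_{k,n_a}$, and we have $\pa_t^2Q_a=-H_a$. So the differentials of the brackets at $v$ are
\begin{gather*}
d\{s,t\}\equiv3\,ds\pmod{dt,dn},\qquad d\{s,n_a\}\equiv H_a\,dt\pmod{dn},\\
d\{t,n_a\}=e_a\,dn_a,\qquad d\{n_a,n_b\}=0 .
\end{gather*}
Now $\kappa^{ij}=\tr(\ad_i\ad_j)$, where $\ad_i(dx_l)=d\{x_i,x_l\}$. We find
$$\kappa^{tt}=9+N,\qquad\kappa^{sn_a}=-(3+e_a)H_a,\qquad\kappa^{tn_a}=\kappa^{n_an_b}=0 .$$
Hence $Q_a(\hat x)$ again has filtration degree at least $e_a+3$, and its symbol is
\begin{equation}\label{kont}
\tfrac1{48}\big(2e_a(3+e_a)+9+N\big)H_a .
\end{equation}
The difference of \eqref{kont} and \eqref{psi} is $c_aH_a$, where $c_a=(N-4e_a-3)/48$. Note that
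\begin{equation}\label{nonzero}
\sum_ac_ae_a=-(N+9)/48\neq0 .
\end{equation}

{\it (c) Normalizing an isomorphism.} Suppose that $\Theta:B^K\to B^\Psi$ is an isomorphism. Since $A_1$ generates $A$, both filtrations are given by the powers of the Jacobson radical. So $\Theta$ induces a graded Poisson automorphism of $A$. This is an automorphism of $C$ composed with a dilation, and the dilation is trivial because $\pi$ has degree $1$. Automorphisms of $C$ act on $B^\Psi$, so we may assume $\gr\Theta=1$.

Let $y\in(A_2)^g$ be the vector of symbols of the $\Theta(x_i)-\pa^{-1}v_i$. By (a) and (b), $dQ_a(y)=0$ for all $a$. So locally $y=\alpha v'+\beta v$, where $\alpha$ is a global function, hence a constant. If $\alpha\neq0$, then $\beta/\alpha$ defines a regular connection on $K$, which is impossible. So $\alpha=0$ and $\beta\in H^0(K)$. Composing $\Theta$ with the automorphism $\pa\mapsto\pa+\beta$ of $B^\Psi$, we may assume $y=0$. The next symbol $b\in(A_3)^g$ then satisfies
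$$dQ_a(b)=c_aH_a\quad\text{for all }a .$$

{\it (d) The contradiction.} Choose the $\nu_a$ as regular functions of $z$, and write $b=\sum c_aH_a\nu_a+\alpha v'+\beta v$ with new local functions $\alpha,\beta$. Set
$$\theta=\sum_ac_a\langle(dQ_a)',\nu_a\rangle-\alpha .$$
The $\nu_a$ are determined modulo $v$ and $v'$. We have $\langle(dQ_a)',v\rangle=0$ and $\langle(dQ_a)',v'\rangle=-H_a$, so $\theta$ does not depend on their choice.

Let $\tilde z$ be another coordinate and $\varphi=dz/d\tilde z$. Then $v$, $b$, $dQ_a$, $\nu_a$, $\alpha$ are multiplied by $\varphi$, $\varphi^3$, $\varphi^{e_a}$, $\varphi^{-e_a}$, $\varphi$ respectively. Therefore
$$\tilde\theta\,d\tilde z=\theta\,dz+\Big(\sum_ac_ae_a\Big)d\log\varphi .$$
So $(\sum c_ae_a)\,c_1(K)=0$ in $H^1(C,K)$. This contradicts \eqref{nonzero}.
\end{proof}

\section{Concluding remarks}\label{final}

\subsection{The normality assumption}

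For $C=\mathbb P^1$ and $D=3\infty$, the algebra $A^{(D)}$ has basis $z^r\xi^{-i}$, $0\leq r\leq i$, and the bracket is $\pm\pa_z\wedge\pa_\xi$. Let $A'$ be the sum of its components of degree
$$i\in\{0,9,12,15\}\cup\{i\geq18,\ i\neq26\}.$$
Neither $25$ nor $26$ is a sum of two positive elements of this set. So $A'$ is a Poisson subalgebra of finite codimension, and it is a finitely generated domain of dimension $2$.

We claim that the product $ab+\frac\hbar2\{a,b\}$ on $A'$ does not extend modulo $\hbar^3$. Thus Theorem \ref{main}, 1) is false for $A'$.

Suppose that $m_2$ is the next term of an extension. The ring $O=\kk[z^{\pm1},\xi^{\pm1}]$ is a localization of $A'$. By HKR, the symmetric part of $m_2$ differs from the Moyal term
$$\tfrac18(a_{zz}b_{\xi\xi}-2a_{z\xi}b_{z\xi}+a_{\xi\xi}b_{zz})$$
by the coboundary of a linear map $h:A'\to O$. For a monomial $a$, let $h_0(a)$ be the coefficient of $z^{-2}\xi^{-2}a$ in $h(a)$. Take $a=z^r\xi^{-i}$ and $b=z^s\xi^{-j}$ in $A'$, with $r,s\in\{0,1\}$, $i,j>0$ and $i+j=24$. Since $A'$ has no component of degree $26$, we get
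$$\tfrac14rsij=h_0(a)+h_0(b)-h_0(ab).$$
The alternating sum over $r$ and $s$ shows that $ij$ is the same for all such pairs $(i,j)$. But $9\cdot15\neq12\cdot12$.

\subsection{Multiple points of $D$}

Theorem \ref{main} applies to every $D$, but for nonreduced $D$ the resulting list involves plane curve singularities. Consider the brackets $\pi+\pi_2+\cdots$, with $\pi_n\in H^0(C,L^{n-1}(D))$, on the undeformed algebra. Near a point of multiplicity $m$, they have the form $\eta^2F(z,\eta)\,\pa_z\wedge\pa_\eta$, with $F(z,0)=z^m$. Since $H^1(L^{n-1})=0$, the coefficient of each $\eta^{n-1}$ in $F$ can be prescribed modulo $z^m$. So the germ $F=0$, which is an invariant of the Poisson deformation, can be given by any Weierstrass polynomial of degree $m$.

\subsection{Higher dimensions}

The proof of Theorem \ref{main} uses dimension $2$ in two places: $HH^3$ vanishes on the smooth locus, and $HH^n(B,B\otimes B)$ begins in the degree that governs deformations. We do not know whether the theorem holds for normal threefolds. We also make no claim that $q_R$ is compatible with ramified coverings, as the pseudodifferential construction is \cite[Section 2.4]{EO}.

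\end{document}
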